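\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\intr}{\operatorname{Int}}
\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[section]
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Complete bounded hypersurfaces of prescribed type:\\ Hadamard's problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\geq 2$. We prove that $\R^{n+1}$ contains a complete, noncompact, bounded, immersed hypersurface with exactly $p$ positive and $q$ negative principal curvatures at every point if, and only if, $p+q=n$ and $p,q\geq 1$. In particular, complete bounded hypersurfaces of negative Gauss--Kronecker curvature exist in every dimension.

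When $p=q$ our examples have their Gauss image in an open hemisphere. The same construction gives complete bounded complex hypersurfaces of negative Ricci curvature.
\vskip .3cm
\noindent {\em 2020 Mathematics Subject Classification. Primary 53C42; Secondary 53A07, 32H02.}
\end{abstract}

\section{Introduction and background}

A complete surface of positive curvature in $\R^3$ bounds a convex set, so it is either compact or unbounded. The problem named after Hadamard \cite{had} asks whether a complete surface of negative curvature has to be unbounded. E.~R.~Rozendorn \cite{roz} found a complete bounded surface of nonpositive curvature. The strict inequality was reached thirty-five years later by N.~Nadirashvili \cite{nad}, whose complete minimal disk in a ball has negative curvature everywhere (see also Collin and Rosenberg \cite{cr}). That one surface answered both Hadamard's question and Calabi's question on bounded minimal surfaces.

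In higher dimensions the two questions separate. Calabi's has just been settled by N.~M.~M\o ller \cite{mol}, who constructs complete bounded minimal hypersurfaces in $\R^{n+1}$ for all $n\geq 3$. His theorem makes no assertion about the rank of the second fundamental form. Here we deal with Hadamard's question. We say that a connected immersed hypersurface, with a chosen unit normal, has {\em type} $(p,q)$ if at every point exactly $p$ principal curvatures are positive and exactly $q$ are negative. Negatively curved surfaces are those of type $(1,1)$. Their $n$-dimensional counterparts are the strictly saddle hypersurfaces, for which $p+q=n$ and $p,q\geq1$. The global geometry of these hypersurfaces has been considered by M.~Gromov \cite{gro} and, in connection with a conjecture of Arnold, by A.~Khovanskii and D.~Novikov \cite{kn}. For $n\geq 3$ we know of no complete bounded example in the literature. Our main result determines all the types that occur.

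\begin{thmA}
Let $n\geq 2$. There is a complete, noncompact, bounded, immersed hypersurface of type $(p,q)$ in $\R^{n+1}$ if, and only if, $p+q=n$ and $p,q\geq 1$. In that case there is a real analytic one.
\end{thmA}

Taking $q=1$ we get, for every $n\geq 2$, a complete hypersurface in the unit ball of $\R^{n+1}$ whose Gauss--Kronecker curvature is negative everywhere.

The usual ways of raising the dimension of Nadirashvili's surface do not give Theorem A. Cylinders are unbounded, and products have higher codimension. Rotating a surface about a plane creates principal curvatures which vanish wherever the normal is parallel to that plane. On a complete nonflat minimal surface such points always exist, because its Gauss image is dense \cite{oss}. We therefore leave the class of minimal surfaces and prove the following.

\begin{thmB}
For every $m\geq 1$ there is a complete bounded immersion of the polydisk $\D^m$ into $\C^m\times\R=\R^{2m+1}$ which is locally the graph of a pluriharmonic function with nondegenerate Hessian. It has type $(m,m)$ and negative scalar curvature, and its Gauss image lies in an open hemisphere.
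\end{thmB}

The restriction on the Gauss image appears to be new even for surfaces in $\R^3$. There is a parallel statement for complex hypersurfaces. P.~Yang \cite{yang} asked for complete bounded complex submanifolds of $\C^N$. The first curves were found by P.~Jones \cite{jon}, and embedded hypersurfaces in every dimension by J.~Globevnik \cite{glo}. A complex submanifold always has nonpositive Ricci curvature, and we obtain the strict inequality in codimension one.

\begin{thmC}
For every $m\geq1$ there is a complete bounded holomorphic immersion $\D^m\to\C^{m+1}$ whose Ricci curvature is negative everywhere.
\end{thmC}

The hypersurface of Theorem B is obtained by adding the height functions of $m$ surfaces, each of which is locally a harmonic graph. Two difficulties arise. The first is to lengthen such a surface without creating flat points or vertical tangent planes. We do this with a deformation which, like that of L\'opez and Ros \cite{lr}, preserves one linear coordinate. It is applied on a labyrinth of the kind introduced by Jorge and Xavier \cite{jx}, in the comb shape used by Nadirashvili. The Pythagorean estimate for the displacement is also Nadirashvili's. Our immersions are not conformal, so the preserved coordinate gives no lower bound for the metric in the corridors of the labyrinth. Claim \ref{cl:maze} replaces that bound. The outcome is Theorem \ref{th:approx}, the analogue for our surfaces of an approximation theorem for minimal disks due to Mart\'{\i}n and Morales \cite[Theorem 1]{mm}, who attribute its idea to Meeks. The uniform version for minimal disks is due to Mart\'{\i}n and Nadirashvili \cite{mn}.

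The second difficulty is that the heights of different surfaces may cancel along a curve, so completeness of the summands does not directly give completeness of the sum. We modify the summands one at a time. Since each modification is uniformly small, the lengths gained earlier survive (Lemma \ref{lem:stable}).

Section \ref{sec:lemmas} contains the statements of these tools, followed by their proofs. In Section \ref{sec:main} we prove Theorems A, B and C, and we close with two restrictions that every example must obey.

\subsection{Hypersurface background}

Curves are assumed to be Lipschitz. If $F$ is an immersion into a Euclidean space, $\ell(\gamma,F)$ denotes the length of $F\circ\gamma$. An immersion of a connected manifold is complete when, for each $L$, the curves with a fixed initial point and $\ell(\gamma,F)\leq L$ all lie in one compact set.

The necessity in Theorem A rests on two classical facts about a complete connected hypersurface $M^n\to\R^{n+1}$, $n\geq2$.
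\begin{enumerate}[(F1)]
\item If the second fundamental form is definite everywhere, then $M$ is embedded as the boundary of a convex set \cite{sac}.
\item If the kernel of the second fundamental form has constant dimension $d>0$, then it is tangent to a foliation whose leaves are mapped onto entire affine $d$-planes \cite{fer}.
\end{enumerate}

\subsection{Background on admissible maps}

We treat the real and the complex case together. Let $\KK$ be $\R$ or $\C$, and let $P:\C\to\KK$ be the real part or the identity, respectively. The space $E=\C\times\KK$ carries the inner product $\langle (a,b),(a',b')\rangle=\re(a\overline{a'}+b\overline{b'})$.

Let $\Omega\subset\C$ be a bounded simply connected domain. A map $X:\Omega\to E$ is {\em admissible} if $X=(f,Ph)$, where $f$ and $h$ are holomorphic and
\begin{equation}\label{eq:adm}
f'\neq0 \quad\text{and}\quad G'\neq 0 \quad\text{everywhere, where } G=h'/f'.
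\end{equation}
It is admissible on $\overline\Omega$ if this holds on a neighborhood of $\overline\Omega$. Admissible maps are harmonic immersions, and the notion is invariant under conformal changes of parameter. Locally we can write $h=\varphi\circ f$. Then $X$ parametrizes the graph of $P\varphi$, and
\begin{equation}\label{eq:phi}
\varphi''\circ f=G'/f'\neq0 .
\end{equation}

We will use Mergelyan's theorem \cite[Theorem 20.5]{rud}: if a compact set in $\C$ has connected complement, then every function continuous on it and holomorphic in its interior is a uniform limit of polynomials.

\section{Preliminary Lemmas}\label{sec:lemmas}

The first lemma stretches an admissible map on one set and almost fixes it on another. In its statement a {\em disk} is a compact set bounded by a Jordan curve made of finitely many segments and circular arcs.

\begin{lemma}[Deformation Lemma]\label{lem:deform}
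Let $X=(f,Ph)$ be admissible on $\Omega$, and let $\nu=(\nu^1,\nu^2)\in E$ be a unit vector with $\nu^2\neq0$. Let $A,B\subset\Omega$ be disjoint disks, joined by a segment $\lambda\subset\Omega$ which meets $A\cup B$ only at its endpoints. For all $T,\eta>0$ there is an admissible map $\widetilde X=(\widetilde f,P\widetilde h)$ on $\Omega$ such that:
\begin{enumerate}[\rm ({a.}1)]
\item $\langle\widetilde X-X,\nu\rangle=0$ on $\Omega$;
\item $|\widetilde X-X|<\eta$ and $|\widetilde f'-f'|<\eta$ on $A$;
\item $|\widetilde f'|>T$ on $B$.
\end{enumerate}
\end{lemma}

Repeated use of this deformation gains a length $s$ at a cost of order $s^2$.

\begin{lemma}[Labyrinth Lemma]\label{lem:maze}
Let $X$ be admissible on $\Omega$, and let $X_0:\Omega\to E$ be continuous with $|X-X_0|<r$ on $\Omega$. Given a compact set $K\subset\Omega$ and $s,\eta>0$, there are an admissible map $\widetilde X$ on $\Omega$ and a compact set $D\subset\Omega$ such that:
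\begin{enumerate}[\rm ({b.}1)]
\item $|\widetilde X-X|<\eta$ on $K$;
\item every curve $\gamma$ in $\Omega$ which starts in $K$ and has $\ell(\gamma,\widetilde X)\leq s$ lies in $D$;
\item $|\widetilde X-X_0|\leq\sqrt{r^2+s^2}+\eta$ along every such curve.
\end{enumerate}
\end{lemma}

Lemmas \ref{lem:deform} and \ref{lem:maze} are needed only for the next result.

\begin{theorem}\label{th:approx}
Let $X$ be admissible on $\Omega$, with $0\in\Omega$. Given a compact set $K\subset\Omega$ and $\varepsilon,L>0$, there are a simply connected domain $\widehat\Omega$ and a map $\widehat X$, admissible on its closure, such that:
\begin{enumerate}[\rm ({c.}1)]
\item $K\cup\{0\}\subset\widehat\Omega\Subset\Omega$;
\item $|\widehat X-X|<\varepsilon$ on all of $\widehat\Omega$;
\item the curves $\gamma$ in the closure of $\widehat\Omega$ which start at $0$ and have $\ell(\gamma,\widehat X)\leq L$ all lie in one compact subset of $\widehat\Omega$.
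\end{enumerate}
\end{theorem}

The last lemma says that properties such as (c.3) are stable under uniformly small perturbations. No control of derivatives is assumed.

\begin{lemma}[Stability Lemma]\label{lem:stable}
Let $Z\subset\C^m$ be compact, with $0\in Z$, and let $F$ be a smooth immersion of a neighborhood of $Z$ into a Euclidean space. Suppose that an open set $O\subset\C^m$ contains every curve $\gamma$ in $Z$ which starts at $0$ and has $\ell(\gamma,F)\leq L$. Then there is $\delta>0$ with the following property. If $\gamma$ is a curve in $Z$ starting at $0$, and $\widetilde F$ is a smooth immersion defined near $\gamma$ with $|\widetilde F-F|<\delta$ along $\gamma$ and $\ell(\gamma,\widetilde F)\leq L$, then $\gamma$ lies in $O$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:deform}}

Put $c=-\overline{\nu^1}/\overline{\nu^2}$, so that $\langle X,\nu\rangle=\re\big(\overline{\nu^2}\,(h-cf)\big)$ for both choices of $\KK$. Let $U=G-c$. For a function $v$ we write
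\[
\Theta_v=G'\,\frac{1-e^{Uv}}{U}=-G'\sum_{k\geq1}\frac{U^{k-1}v^k}{k!}.
\]
The series shows that the zeros of $U$ cause no singularities.

Let $z_0\in A$ be the initial point of $\lambda$. Given a polynomial $v$, define holomorphic functions on $\Omega$ by
\[
\psi=\int_{z_0}^z\Theta_v\,dz,\qquad \widetilde f=f(z_0)+\int_{z_0}^z e^{\psi}f'\,dz,\qquad \widetilde h=h+c(\widetilde f-f).
\]
Then $\widetilde f'=e^\psi f'\neq0$ and $\widetilde G=\widetilde h'/\widetilde f'=c+Ue^{-\psi}$. Hence
\[
\widetilde G'=e^{-\psi}(G'-U\Theta_v)=G'e^{Uv-\psi}\neq0 .
\]
So $\widetilde X$ is admissible for every $v$. It satisfies (a.1), because $\widetilde h-c\widetilde f=h-cf$.

To choose $v$, we first construct a continuous function $v_0$ on $A\cup\lambda\cup B$ which vanishes on $A\cup B$ and satisfies
\begin{equation}\label{eq:big}
\re\int_\lambda\Theta_{v_0}\,dz>\log\frac{T}{\min_B|f'|}.
\end{equation}
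Since $U$ is not constant, there is a closed subsegment in the interior of $\lambda$ on which $U\neq0$. Parametrize it by $t\in[0,1]$ and write $G'\,dz/U=a(t)\,dt$, where $a$ is continuous and has no zeros. Take a continuous real function $\beta$ with $\beta(0)=\beta(1)=0$ and $-ae^{\ii\beta}>0$ on $[\frac13,\frac23]$. Take also a continuous $\chi\geq0$, supported in $[\frac13,\frac23]$ and not identically zero. Set $v_0=(\ii\beta+R\chi)/U$ on the subsegment and $v_0=0$ elsewhere. The left side of \eqref{eq:big} equals $\re\int_0^1a\,(1-e^{\ii\beta+R\chi})\,dt$, which tends to $+\infty$ with $R$. We fix $R$ so that \eqref{eq:big} holds.

The set $A\cup\lambda\cup B$ has connected complement, so we can let the polynomial $v$ tend to $v_0$ uniformly on it. Then $\Theta_v\to\Theta_{v_0}$ uniformly there. Points of a disk can be joined within it by curves of bounded length. Therefore $\psi\to0$ uniformly on $A$, and $\psi\to\int_\lambda\Theta_{v_0}\,dz$ uniformly on $B$. The first limit gives (a.2), and the second, with \eqref{eq:big}, gives (a.3). \qed

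\subsection{Proof of Lemma \ref{lem:maze}}

By the Riemann mapping theorem we may assume that $\Omega$ is a round disk with $K\subset\D\subset\overline\D\subset\Omega$. We take $D=\overline\D$. Fix $0<\delta<\eta$ such that
\begin{equation}\label{eq:delta}
\sqrt{r^2+2r\delta+(s+2\delta)^2}+2\delta\leq\sqrt{r^2+s^2}+\eta .
\end{equation}

\medskip
\noindent{\bf Sectors and directions.} For an even integer $N\geq4$ and a small $\tau>0$, put $\alpha=2\pi/N$, $\theta_j=j\alpha$ and
\[
S_j=\{te^{\ii\theta}: 1-\tau\leq t\leq1,\ |\theta-\theta_j|\leq\alpha\},
\]
with indices of sets taken modulo $N$. We choose $N$ large and $\tau$ small so that $K\subset\{|z|<1-\tau\}$, the map $X$ is injective on each $S_j$, and both $X$ and $X-X_0$ have oscillation less than $\delta$ on each $S_j$. Inside $S_k$ we single out two disjoint polar rectangles:
\begin{align*}
Q_k^-&=\{te^{\ii\theta}:1-\tau\leq t\leq 1,\ \theta_k+\tfrac15\alpha\leq\theta\leq\theta_k+\tfrac25\alpha\},\\
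Q_k^+&=\{te^{\ii\theta}:1-\tau\leq t\leq 1,\ \theta_k+\tfrac35\alpha\leq\theta\leq\theta_k+\tfrac45\alpha\}.
\end{align*}
Choose numbers $t_j\in[0,r]$ and unit vectors $\nu_j\in E$ with
\begin{equation}\label{eq:dir}
|X-X_0-t_j\nu_j|<2\delta\quad\text{on }S_j .
\end{equation}
Each rectangle has two corners on the unit circle, and the values of $X$ at these corners differ by a nonzero vector. After a small perturbation, no $\nu_j$ is orthogonal to any of these $2N$ vectors, and every $\nu_j$ has nonzero last component. We now decrease $\tau$, which preserves all the previous conditions, and obtain $\mu>0$ such that, for all $j$ and $k$:
\begin{enumerate}[({A}.1)]
\item $|X(z)-X(z')|\geq3\mu$ if $z\in Q_k^-$ and $z'\in Q_k^+$;
\item $|\langle X(z)-X(z'),\nu_j\rangle|\geq3\mu$ if $z$ and $z'$ lie on opposite radial sides of $Q_k^-$, or of $Q_k^+$.
\end{enumerate}

\medskip
\noindent{\bf The labyrinth.} Fix an integer $J$ with $(J-1)\mu>s$, and radii $1-\tau<\rho_0<\rho_1<\dots<\rho_J<1$. The comb $C_j$ is the union of the radial segment $\{te^{\ii\theta_j}:\rho_0\leq t\leq1\}$ and the arcs
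\[
\{\rho_le^{\ii\theta}:|\theta-\theta_j|\leq\tfrac9{10}\alpha\},\qquad 1\leq l\leq J,\quad l\equiv j \pmod 2 .
\]
The $N$ combs are pairwise disjoint. To thicken them we use the maximum metric in the polar coordinates $(t,\theta)$. Let $B_j$ be the set of points of $\overline\D$ at distance at most $\kappa$ from $C_j$, and $V_j$ the set of those at distance less than $2\kappa$. For small $\kappa$ the sets $\overline{V_j}$ are pairwise disjoint and $\overline{V_j}\subset S_j$. Moreover, $A_j=\overline\D\setminus V_j$ and $B_j$ are disjoint disks, joined by the segment $\lambda_j=\{te^{\ii\theta_j}:\rho_0-2\kappa\leq t\leq\rho_0-\kappa\}$ as Lemma \ref{lem:deform} requires.

Let $d>0$ be the least of the Euclidean distances between $C_j$ and $\overline\D\setminus B_j$. Put $T=s/d$ and $\varepsilon=\min\{\delta,\mu\}$. Starting from $Y_0=X$, we obtain $Y_j$ from $Y_{j-1}$, for $j=1,\dots,N$, by applying Lemma \ref{lem:deform} with the data $\nu_j,A_j,B_j,\lambda_j,T$. We take the error in (a.2) less than $\varepsilon/N$. We also take it so small that inequality (a.3) persists on the compact sets $B_1,\dots,B_{j-1}\subset A_j$. Since $V_j\subset A_k$ for $k\neq j$, the map $\widetilde X=Y_N=(\widetilde f,P\widetilde h)$ satisfies:
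\begin{enumerate}[({B}.1)]
\item $|\widetilde X-X|<\varepsilon$ on $\overline\D\setminus\bigcup_jV_j$;
\item $|\langle\widetilde X-X,\nu_j\rangle|<\varepsilon$ on $V_j$;
\item $|\widetilde f'|>T$ on every $B_j$.
\end{enumerate}
Item (b.1) follows from (B.1). For the rest of the proof, $\gamma$ is a curve which starts in $K$ and has $\ell(\gamma,\widetilde X)\leq s$. The two claims below are items (b.2) and (b.3).

\begin{claim}\label{cl:maze}
The curve $\gamma$ lies in $\{|z|<\rho_J\}$.
\end{claim}
\begin{proof}
Suppose not, and stop $\gamma$ when it first reaches $|z|=\rho_J$. This curve misses the combs. Otherwise it would contain an arc of Euclidean length at least $d$ in some $B_j$, and (B.3) would give $\ell(\gamma,\widetilde X)>s$.

For $1\leq l<J$, let $\gamma_l$ be the subarc which ends at the first visit to $|z|=\rho_{l+1}$ and begins at the last earlier visit to $|z|=\rho_l$. These subarcs do not overlap in time, and $\gamma_l$ lies in $\{\rho_l\leq|z|\leq\rho_{l+1}\}$. Choose a continuous argument along $\gamma_l$. As the combs are avoided, its initial and final values are within $\alpha/10$ of $\theta_j$ and $\theta_{j'}$, for some integers $j$ and $j'$ of opposite parity. So the argument runs through a whole interval $[\theta_k+\frac15\alpha,\theta_k+\frac45\alpha]$. Consequently $\gamma_l$ has subarcs $\gamma^-\subset Q_k^-$ and $\gamma^+\subset Q_k^+$, each of which joins the two radial sides of its rectangle.

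\smallskip
\noindent{\bf Case 1.} One of $\gamma^-,\gamma^+$ lies in $\bigcup_jV_j$. Being connected, it lies in a single $V_j$. By (A.2) and (B.2), the values of $\langle\widetilde X,\nu_j\rangle$ at its endpoints differ by at least $3\mu-2\varepsilon\geq\mu$.

\smallskip
\noindent{\bf Case 2.} Each of $\gamma^-,\gamma^+$ has a point outside $\bigcup_jV_j$. By (A.1) and (B.1), the values of $\widetilde X$ at these two points differ by at least $3\mu-2\varepsilon\geq\mu$.

\smallskip
In both cases $\ell(\gamma_l,\widetilde X)\geq\mu$. Summing over $l$ gives $\ell(\gamma,\widetilde X)\geq(J-1)\mu>s$, a contradiction.
\end{proof}

\begin{claim}
At every point $z$ of $\gamma$ we have $|\widetilde X(z)-X_0(z)|\leq\sqrt{r^2+s^2}+\eta$.
\end{claim}
\begin{proof}
If $z\notin\bigcup_jV_j$, then (B.1) gives the bound $r+\delta$. Suppose that $z\in V_j$, and put $e=\widetilde X(z)-X(z)$. Before reaching $z$ the curve passes through a point $z'\in\overline{V_j}\setminus V_j$. This point belongs to $S_j$ and to none of the sets $V_k$. Thus
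\[
|e|\leq|\widetilde X(z)-\widetilde X(z')|+|\widetilde X(z')-X(z')|+|X(z')-X(z)|\leq s+2\delta .
\]
Also $|\langle e,\nu_j\rangle|<\delta$, by (B.2). Using \eqref{eq:dir} we get
\[
|\widetilde X(z)-X_0(z)|\leq|t_j\nu_j+e|+2\delta\leq\sqrt{r^2+2r\delta+(s+2\delta)^2}+2\delta ,
\]
and \eqref{eq:delta} finishes the proof of the claim and of the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th:approx}}

We may assume $0\in K$. Choose an integer $M$ so large that $s=2L/M$ satisfies $s\sqrt{2M+1}<\varepsilon$, and put $r_k=s\sqrt{2k+1}$. We construct simply connected domains $\Omega=\Omega_0\supset\Omega_1\supset\dots\supset\Omega_M\supset K$, and admissible maps $Y_k$ on $\Omega_k$, such that:
\begin{enumerate}[({C}.1$_k$)]
\item $|Y_k-X|<r_k$ on $\Omega_k$;
\item the curves $\gamma$ in $\Omega_k$ which start at $0$ and have $\ell(\gamma,Y_k)\leq ks/2$ all lie in one compact subset of $\Omega_k$.
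\end{enumerate}
The map $Y_0=X$ has these properties. Suppose that $Y_k$ is given. Take a connected compact set $H\subset\Omega_k$ whose interior contains $K$ and the compact set of (C.2$_k$). Apply Lemma \ref{lem:maze} on $\Omega_k$ to the map $Y_k$, with $X$ as the reference map $X_0$, with $r=r_k$, and with a compact neighborhood of $H$ in the role of $K$. Call the resulting map $Y_{k+1}$, and let $D$ be the resulting compact set.

We impose two smallness conditions on $\eta$. The first is $\sqrt{r_k^2+s^2}+\eta<r_{k+1}$. The second is that every curve in $H$ with $\ell(\gamma,Y_k)\geq ks/2$ has $\ell(\gamma,Y_{k+1})\geq(k-1)s/2$. This can be achieved because the maps are harmonic, so that (b.1) makes their differentials uniformly close on $H$.

Let $\gamma$ be a curve in $\Omega_k$ from $0$ with $\ell(\gamma,Y_{k+1})\leq(k+1)s/2$. If it leaves $H$, then its initial part, up to the first point of $\partial H$, has $Y_k$-length greater than $ks/2$. The remaining part then has $Y_{k+1}$-length at most $s$. In any case, each point of $\gamma$ lies on a curve, possibly constant, which starts in $H$ and has $Y_{k+1}$-length at most $s$. By (b.2) and (b.3), both $\gamma$ and $H$ lie in the component $H'$ through $0$ of the compact set
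\[
\Big\{z\in D:\ |Y_{k+1}(z)-X(z)|\leq\sqrt{r_k^2+s^2}+\eta\Big\}.
\]
Let $\Omega_{k+1}$ be the component through $0$ of $\{z\in\Omega_k:|Y_{k+1}(z)-X(z)|<r_{k+1}\}$. It is simply connected by the maximum principle, since $|Y_{k+1}-X|$ is subharmonic. It contains the compact set $H'$. This gives (C.1$_{k+1}$) and (C.2$_{k+1}$).

Finally, let $\widehat X=Y_M$, and let $\widehat\Omega\Subset\Omega_M$ be a simply connected domain containing $K$ and the compact set of (C.2$_M$). Since $r_M<\varepsilon$ and $Ms/2=L$, items (c.1), (c.2) and (c.3) hold. \qed

\subsection{Proof of Lemma \ref{lem:stable}}

Since $F$ is an immersion near the compact set $Z$, there are $b,C>0$ such that
\begin{equation}\label{eq:bilip}
|z-z'|\leq C\,|F(z)-F(z')|\qquad\text{for } z,z'\in Z \text{ with } |z-z'|\leq b .
\end{equation}
Suppose that the lemma fails. Then there are curves $\gamma_j:[0,1]\to Z$ and immersions $F_j$ with $\gamma_j(0)=0$, $\gamma_j(1)\notin O$, $\ell(\gamma_j,F_j)\leq L$, and $|F_j-F|<1/j$ along $\gamma_j$. Parametrize $\gamma_j$ so that $F_j\circ\gamma_j$ has constant speed. Then
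\begin{equation}\label{eq:almost}
|F(\gamma_j(t))-F(\gamma_j(t'))|\leq L|t-t'|+2/j .
\end{equation}
Assume that $C(L|t-t'|+2/j)<b$. By \eqref{eq:bilip} and \eqref{eq:almost}, the distance from $\gamma_j(t)$ cannot take the value $b$ between the times $t$ and $t'$. So it stays below $b$, and
\[
|\gamma_j(t)-\gamma_j(t')|\leq C(L|t-t'|+2/j).
\]
Hence the $\gamma_j$ are equicontinuous, and a subsequence converges uniformly to a Lipschitz curve $\gamma$ in $Z$. We have $\gamma(0)=0$ and $\gamma(1)\notin O$, while \eqref{eq:almost} gives $\ell(\gamma,F)\leq L$. This contradicts the hypothesis. \qed

\section{Proof of the main Theorems}\label{sec:main}

Given admissible maps $X_k=(f_k,Ph_k)$ on domains $\Omega_k$, $k=1,\dots,m$, we define their {\em sum} to be the map $F:\Omega_1\times\dots\times\Omega_m\to\C^m\times\KK$,
\[
F(z_1,\dots,z_m)=\Big(f_1(z_1),\dots,f_m(z_m),\ \sum_{k=1}^mPh_k(z_k)\Big).
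\]
It is an immersion, because no $f_k'$ vanishes. The three theorems of the introduction will be deduced from the following one.

\begin{theorem}\label{th:sum}
For every $m\geq1$, and for $\KK=\R$ or $\C$, there are admissible maps $X_1,\dots,X_m$ on $\D$ whose sum is complete and bounded.
\end{theorem}

\begin{proof}
For each $k$ we start with $\Omega_k^0=\D$, $K_k^0=\{|z|\leq\frac12\}$ and $X_k^0(z)=(z,Pz^2)$. By the Cauchy estimates for harmonic functions there is $\delta_0>0$ with the following property. If $f$ and $h$ are holomorphic near $K_k^0$ and $|(f,Ph)-X_k^0|<\delta_0$ on $K_k^0$, then
\begin{equation}\label{eq:origin}
f'(0)\neq0\qquad\text{and}\qquad (f'h''-f''h')(0)\neq0 .
\end{equation}

Let $k(i)\in\{1,\dots,m\}$ be the residue of $i$ modulo $m$. For $i\geq1$ and $1\leq k\leq m$ we construct simply connected domains $\Omega_k^i$, closed Jordan domains $K_k^i\subset\Omega_k^i$, maps $X_k^i$ admissible on $\overline{\Omega_k^i}$, and numbers $\delta_i>0$. Write $F^i$ for the sum of $X_1^i,\dots,X_m^i$, and $Z^i=\overline{\Omega_1^i}\times\dots\times\overline{\Omega_m^i}$. The requirements are:
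\begin{enumerate}[(I$_i$)]
\item $K_k^{i-1}\subset\intr K_k^i$ and $\Omega_k^i\subset\Omega_k^{i-1}$, for all $k$;
\item $|X_k^i-X_k^{i-1}|<\varepsilon_i$ on $\Omega_k^i$, where $\varepsilon_i=2^{-i}\min\{\delta_0,\dots,\delta_{i-1}\}$, and $X_k^i=X_k^{i-1}$ for $k\neq k(i)$;
\item if $\gamma$ is a curve in $Z^i$ starting at $0$, and $\widetilde F$ is a smooth immersion near $\gamma$ with $|\widetilde F-F^i|<\delta_i$ along $\gamma$ and $\ell(\gamma,\widetilde F)\leq i$, then the $k(i)$-th coordinate of $\gamma$ stays in $K_{k(i)}^i$.
\end{enumerate}

Suppose that stage $i-1$ is complete, and put $k=k(i)$. For $l\neq k$ we keep the domain and the map unchanged. These maps are admissible on the closures of their domains, so their functions $G_l=h_l'/f_l'$ are bounded there by some $\Lambda\geq0$. If $F$ is the sum of these maps and of {\em any} admissible $X_k$, and $u$ is the last coordinate of $F$, then $d(Ph_k)=du-\sum_{l\neq k}P(G_l\,df_l)$. Hence
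\begin{equation}\label{eq:slope}
|dX_k|\leq(1+m\Lambda)\,|dF| .
\end{equation}
Apply Theorem \ref{th:approx} to $X_k^{i-1}$ on $\Omega_k^{i-1}$, with
\[
K=K_k^{i-1},\qquad\varepsilon=\varepsilon_i,\qquad L=(1+m\Lambda)\,i .
\]
This defines $\Omega_k^i$ and $X_k^i$. Next choose all the sets $K_l^i$ so that (I$_i$) holds and $\intr K_k^i$ contains the compact set of (c.3). By \eqref{eq:slope}, every curve in $Z^i$ from $0$ with $\ell(\gamma,F^i)\leq i$ lies in the open set $O=\{z:z_k\in\intr K_k^i\}$. Lemma \ref{lem:stable} now provides $\delta_i$ satisfying (III$_i$). This ends the recursion.

Put $\Sigma_k=\bigcup_iK_k^i$ and $\Sigma=\Sigma_1\times\dots\times\Sigma_m$. By (I$_i$), each $\Sigma_k$ is a bounded simply connected domain, contained in every $\Omega_k^i$. By (II$_i$), the maps $X_k^i$ converge uniformly on $\Sigma_k$ to a map $X_k$. The sums $F^i$ converge uniformly on $\Sigma$ to a map $F$, and
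\begin{equation}\label{eq:tail}
|F-F^i|<\sum_{j>i}\varepsilon_j\leq\delta_i\quad\text{on }\Sigma,\qquad i\geq0 .
\end{equation}
In particular $F$ is bounded.

\begin{claim}
Each $X_k$ is admissible on $\Sigma_k$.
\end{claim}
\begin{proof}
Write $X_k^i=(f^i,Ph^i)$. The derivative of $h^i$ is determined by the differential of $Ph^i$. So $(f^i)'$ and $(h^i)'$ converge locally uniformly, and $X_k=(f,Ph)$, where $f'$ and $h'$ are their limits. By \eqref{eq:adm} and the identity $f'h''-f''h'=(f')^2G'$, the functions $f'$ and $f'h''-f''h'$ are limits of holomorphic functions without zeros. They do not vanish at $0$, by \eqref{eq:origin}, since $|X_k-X_k^0|<\delta_0$. By Hurwitz's theorem they vanish nowhere.
\end{proof}

\begin{claim}
The immersion $F$ is complete.
\end{claim}
\begin{proof}
Fix $L>0$. For each $k$ choose $i_k\geq L$ with $k(i_k)=k$. By \eqref{eq:tail} we may take $\widetilde F=F$ in (III$_{i_k}$). Thus every curve in $\Sigma$ from $0$ with $\ell(\gamma,F)\leq L$ lies in the compact set $K_1^{i_1}\times\dots\times K_m^{i_m}\subset\Sigma$.
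\end{proof}

Composing each $X_k$ with a conformal map of $\D$ onto $\Sigma_k$ proves the theorem.
\end{proof}

By \eqref{eq:phi}, in the local coordinates $w_k=f_k(z_k)$ the immersion $F$ of Theorem \ref{th:sum} is the graph of $P\Phi$, where
\[
\Phi(w)=\varphi_1(w_1)+\dots+\varphi_m(w_m),\qquad\varphi_k''\neq0 .
\]

\begin{proof}[Proof of Theorem B]
Take $\KK=\R$ and $u=\re\Phi$. The Hessian of $u$ is the quadratic form $\xi\mapsto\re\sum_k\varphi_k''\xi_k^2$ on $\C^m$. Each summand has signature $(1,1)$ on its own coordinate plane, so the graph has type $(m,m)$. Put $W=\sqrt{1+|\nabla u|^2}$. The upward unit normal $(-\nabla u,1)/W$ is globally defined and lies in an open hemisphere.

The scalar curvature is $(\operatorname{tr}A)^2-|A|^2$, where $A$ is the shape operator. Choose a unit vector $e\in\C^m$ with $\nabla u=|\nabla u|\,e$, and let $a=D^2u(e,e)$. Since $u$ is harmonic, $\operatorname{tr}A=-a|\nabla u|^2/W^3$. The unit vector $(\ii e,0)$ is tangent to the graph and has normal curvature $-a/W$, so $|A|\geq|a|/W$. If $a\neq0$ this gives $|\operatorname{tr}A|<|A|$. If $a=0$ the same inequality holds, because $A\neq0$.
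\end{proof}

\begin{proof}[Proof of Theorem C]
Take $\KK=\C$. The second fundamental form $\mathrm{II}(\xi,\xi')$ of the graph of $\Phi$ is the normal component of $(0,\sum_k\varphi_k''\xi_k\xi_k')$. The last coordinate axis is transverse to the graph, so $\mathrm{II}(\xi,\cdot)\neq0$ whenever $\xi\neq0$. Complex submanifolds are minimal. Hence, for an orthonormal tangent frame $\{e_a\}$, the Gauss equation gives $\operatorname{Ric}(\xi,\xi)=-\sum_a|\mathrm{II}(\xi,e_a)|^2<0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Consider a complete bounded hypersurface of type $(p,q)$. If $p+q<n$, its image contains a line by (F2), which is impossible. If $p=n$ or $q=n$, it is compact by (F1). This proves the necessity.

Conversely, let $p+q=n$ and $p,q\geq1$. Reversing the normal exchanges $p$ and $q$, so we may assume $p\geq q$. Put $m=q$ and $j=p-q$. If $j=0$, Theorem B gives the example. Suppose that $j\geq1$, and let $F=(f,u):\D^m\to\C^m\times\R$ be the immersion of Theorem B. Since $u$ is bounded, a translation makes $u\geq1$. Define
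\[
\Psi:\D^m\times\Sp^j\longrightarrow\C^m\times\R^{j+1}=\R^{n+1},\qquad\Psi(z,\sigma)=\big(f(z),\,u(z)\,\sigma\big).
\]
This map is real analytic and bounded, and its domain is connected, noncompact and of dimension $2m+j=n$. The induced metric is $|dF|^2+u^2|d\sigma|^2$, which dominates a complete product metric. So $\Psi$ is a complete immersion.

In the local coordinates $w=f(z)$ we have $\Psi=(w,u(w)\sigma)$, with unit normal $(\nabla u,-\sigma)/W$. The mixed second derivatives of $\Psi$ are tangent to the sphere factor, and hence orthogonal to this normal. The second fundamental form is therefore
\[
\frac1W\big(-D^2u+u\,|d\sigma|^2\big).
\]
The first term has signature $(m,m)$ on $\C^m$, and the second is positive definite on $T_\sigma\Sp^j$. Thus $\Psi$ has type $(m+j,m)=(p,q)$.
\end{proof}

We end by showing that the hemisphere in Theorem B cannot be replaced by a smaller spherical cap, and that none of the hypersurfaces in Theorem A can have bounded curvature. Both arguments are standard.

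\begin{proposition}
Let $x:M^n\to\R^{n+1}$ be a complete bounded hypersurface of type $(p,q)$, with $p,q\geq1$ and unit normal $\nu$. Then the closure of $\nu(M)$ lies in no open hemisphere, and the sectional curvature of $M$ is not bounded below.
\end{proposition}
\begin{proof}
Suppose that $\langle\nu,e\rangle\geq c>0$ for a unit vector $e$. The orthogonal projection $M\to e^\perp$ is then a local diffeomorphism which multiplies lengths by at least $c$. By completeness it is a covering map. In particular it is onto, which contradicts boundedness.

Suppose now that the sectional curvature is bounded below. By Omori's theorem \cite{omo}, every smooth function on $M$ which is bounded above has, at some point, Hessian smaller than the metric $g$. The Hessian of $|x|^2/2$ is $g+\langle x,\nu\rangle\,\mathrm{II}$. So the second fundamental form $\mathrm{II}$ is definite at some point, contrary to $p,q\geq1$.
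\end{proof}

Our examples are only immersed. We do not know whether every type in Theorem A is realized by an embedded hypersurface, nor whether a complete bounded hypersurface of $\R^{n+1}$, $n\geq3$, can have negative Ricci curvature everywhere.

\end{document}
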